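\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Approximating elements by nilpotents]{Approximating elements of $C^*$-algebras by nilpotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Halmos's seventh problem asks whether quasinilpotent Hilbert space operators are norm limits of nilpotent ones. We solve its version for arbitrary $C^*$-algebras: the distance from any element $x$ to the nilpotent elements of the algebra is at most the spectral radius of $x$. This bound is sharp, and the order of the approximating nilpotent is controlled explicitly. The bound also holds for noncommuting tuples and in $JB^*$-algebras. We obtain sharp bounds of the same kind for the distance to elements of smaller spectral radius, to elements similar to self-adjoint ones, and to algebraic elements.
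\end{abstract}

\subjclass[2020]{46L05, 47A58, 47A10, 46L70}
\maketitle

\section{Introduction}

All $C^*$-algebras in this paper are complex and, unless we say otherwise, unital. For an element $x$ of a $C^*$-algebra $A$, its spectrum is $\sigma(x)$ and its spectral radius is $r(x)$. We put
$$
N_m(A)=\{y\in A: y^m=0\},\qquad N(A)=\bigcup_{m\ge1}N_m(A),
$$
and let $Q(A)$ be the set of \emph{quasinilpotent} elements, that is, those with spectral radius $0$.

The seventh of Halmos's ten problems \cite{Hal} asks whether $Q(A)\subseteq\overline{N(A)}$ for $A=B(H)$, the algebra of bounded operators on a Hilbert space. Apostol and Voiculescu \cite{AV} proved that it does. The question makes sense in every $C^*$-algebra.

\begin{problem}\label{P1}
Let $A$ be a $C^*$-algebra, and let $x\in A$ satisfy
\begin{equation}\label{eq}
r(x)=0.
\end{equation}
Is $x$ a norm limit of nilpotent elements of $A$?
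\end{problem}

Equivalently, can the nilpotents that approximate a quasinilpotent operator be found in the $C^*$-algebra it generates?

For $B(H)$ much more is known. Apostol, Foia\c s and Voiculescu \cite{AFV} described the closure of the nilpotents, and distance estimates can be found in the paper of Apostol and Salinas \cite{AS} and in Herrero's book \cite{Her}. That theory relies on decompositions of the underlying space, whereas a $C^*$-algebra may have no nontrivial projections. Skoufranis \cite{Sko} studied the normal elements of $\overline{N(A)}$ and $\overline{Q(A)}$ for several classes of $C^*$-algebras. Shulman \cite{Sh2} showed that the reverse inclusion $\overline{N(A)}\subseteq Q(A)$ holds exactly when $A$ is of type I. By the lifting theorems of Olsen and Pedersen \cite{OP} and Shulman \cite{Sh1}, for each fixed $k$ a contraction with sufficiently small $k$th power is close to $N_k(A)$. Problem \ref{P1}, however, requires control as $k\to\infty$. We know of no earlier solution for general $A$.

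In Section \ref{S2} we show that the answer is always affirmative. In fact, our main result gives
\begin{equation}\label{emain}
\dist\bigl(x,N(A)\bigr)\le r(x)\quad\mbox{for all $x\in A$.}
\end{equation}
We prove this for tuples, with an explicit bound for each order of nilpotency. We then show that the approximation can respect a transposition, and deduce \eqref{emain} for $JB^*$-algebras.

For a matrix, \eqref{emain} follows by deleting the diagonal of a Schur triangular form. By changing that diagonal in other ways one can move the eigenvalues anywhere, at a cost equal to the largest displacement. This leads to a broader question.

\begin{problem}\label{P2}
Let $A$ be a $C^*$-algebra and let $x\in A$. How large a perturbation is needed to move $\sigma(x)$ into a given set?
\end{problem}

In Section \ref{S3} we show that for a disc or a line the bound for matrices is valid in every $C^*$-algebra. Section \ref{S4} contains two applications of \eqref{emain}: a sharp estimate for the distance to algebraic elements, and a description of $\overline{N(A)}$ for algebras of type I.

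The proofs have a common pattern. Spectral information about $x$ is first converted into a norm estimate for a similar element $e^hxe^{-h}$. This step is classical; see Rota \cite{Rota}, Murphy and West \cite{MW}, and, for tuples, Bunce \cite{Bun}. The similarity may be arbitrarily ill conditioned, so a small perturbation of $e^hxe^{-h}$ need not correspond to a small perturbation of $x$. We therefore perturb $x$ itself, by a weighted average of unitary conjugates of an element whose norm has been estimated. The use of Fourier kernels to cut out triangular parts of an element comes from the theory of spectral subspaces \cite{Arv}, although we need no results of that theory.

\section{The condition $r(x)=0$}\label{S2}

Adjoints cannot be avoided in Problem \ref{P1}. The norm closed algebra generated by an injective quasinilpotent unilateral weighted shift embeds into the algebra of formal power series, so it has no nonzero nilpotents.

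\subsection{Tools}
It costs nothing to work with tuples. For $x=(x_1,\dots,x_d)\in A^d$ and $a\in A$ set
$$
\Phi_x(a)=\sum_{i=1}^d x_i^*ax_i,\qquad \|x\|=\|\Phi_x(1)\|^{1/2},\qquad
r(x)=\lim_{n\to\infty}\|\Phi_x^n(1)\|^{1/(2n)}.
$$
The limit exists because $\Phi_x$ is a positive map, so that $\|\Phi_x^n(1)\|=\|\Phi_x^n\|$. For $d=1$ the $C^*$-identity shows that these are the usual norm and spectral radius. In general $\|x\|$ is the norm of the column with entries $x_i$. Products $axb$ with $a,b\in A$ are taken entrywise, and $\|uxu^*\|=\|x\|$ for every unitary $u$.

Let $N_m^d(A)$ be the set of all $y\in A^d$ such that $y_{i_1}y_{i_2}\cdots y_{i_m}=0$ for every choice of indices. The union $N^d(A)$ of these sets consists of the tuples that generate a nilpotent algebra.

The first lemma is a finite form of Rota's construction.

\begin{lemma}\label{Lrota}
Let $x\in A^d$, $\rho>0$ and $k\ge1$ satisfy $\|\Phi_x^k(1)\|\le\rho^{2k}$. Put
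\begin{equation}\label{ep}
p=\sum_{j=0}^{k-1}\rho^{-2j}\Phi_x^j(1),\qquad h=\tfrac12\log p.
\end{equation}
Then $h\ge0$, $\Phi_x(p)\le\rho^2p$, and $\|e^hxe^{-h}\|\le\rho$.
\end{lemma}

\begin{proof}
We have $p\ge1$, so $h$ is well defined and positive. Further,
$$
\Phi_x(p)=\rho^2\bigl(p-1+\rho^{-2k}\Phi_x^k(1)\bigr)\le\rho^2p.
$$
Consequently $\|e^hxe^{-h}\|^2=\|p^{-1/2}\Phi_x(p)p^{-1/2}\|\le\rho^2$.
\end{proof}

If $\rho>r(x)$, the hypothesis of Lemma \ref{Lrota} holds for all large $k$.

The next lemma takes the place of the triangular form. Its point is that the norm estimate does not involve $\|h\|$, which affects only the order of nilpotency.

\begin{lemma}\label{Lsplit}
Let $h\in A$ be positive, and let $c\ge0$ and $m\ge1$ satisfy $mc\ge\|h\|$. Define $E:A\to A$ by
\begin{equation}\label{eE}
E(a)=\frac1\pi\int_{\R}e^{(1+it)c}\,e^{(1+it)h}\,a\,e^{-(1+it)h}\,\frac{dt}{1+t^2},
\end{equation}
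and apply $E$ to tuples entrywise. Then for every $x\in A^d$:
\begin{enumerate}
\item[(i)] $\|E(x)\|\le e^c\,\|e^hxe^{-h}\|$.
\item[(ii)] $x-E(x)\in N^d_m(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{eE} a bounded norm continuous function is integrated against the probability measure $dt/(\pi(1+t^2))$, so the integral converges in $A$. Since $e^{ith}$ is unitary, the integrand for $E(x)$ has norm $e^c\|e^hxe^{-h}\|$ for every $t$. This gives (i). We put $y=x-E(x)$ and prove (ii) in two steps.

\smallskip
{\bf Claim 1:} {\em If $\sigma(h)$ is finite, then $y\in N_m^d(A)$.}
\smallskip

Write $h=\sum_\lambda\lambda q_\lambda$, where $\lambda$ runs over $\sigma(h)\subseteq[0,\|h\|]$ and the $q_\lambda$ are the spectral projections. Recall that
$$
\frac1\pi\int_\R\frac{e^{ist}}{1+t^2}\,dt=e^{-|s|}\quad\mbox{for all $s\in\R$.}
$$
It follows that
$$
q_\lambda E(a)q_\mu=e^{s-|s|}\,q_\lambda aq_\mu,\quad\mbox{where $s=\lambda-\mu+c$.}
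$$
The scalar factor equals $1$ when $s\ge0$. Hence $q_\lambda y_iq_\mu=0$ unless $\lambda<\mu-c$. Now $y_{i_1}\cdots y_{i_m}$ is the sum of the terms
$$
q_{\lambda_0}y_{i_1}q_{\lambda_1}y_{i_2}\cdots y_{i_m}q_{\lambda_m}.
$$
A nonzero term would have $\lambda_0<\lambda_m-mc\le\|h\|-mc\le0$, which is impossible.

\smallskip
{\bf Claim 2:} {\em If $h$ is arbitrary, then $y\in N_m^d(A)$.}
\smallskip

Represent $A$ faithfully and unitally on a Hilbert space $H$. By the spectral theorem there are operators $h_n\in B(H)$ with finite spectrum such that $0\le h_n\le\|h\|$ and $\|h_n-h\|\to0$. Define $E_n:B(H)\to B(H)$ by \eqref{eE}, with $h_n$ in place of $h$ and with the same $c$. For each $a\in A$ the integrands converge in norm at every $t$, and they are bounded by $e^{c+\|h\|}\|a\|$. Dominated convergence gives $\|E_n(a)-E(a)\|\to0$.

By Claim 1, applied in $B(H)$, every product of $m$ entries of $x-E_n(x)$ is zero. Since $m$ does not depend on $n$, the same holds for the limit $y$, whose entries lie in $A$.
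\end{proof}

\subsection{The $C^*$-algebra case}
Combining the two lemmas gives our main result.

\begin{theorem}\label{Tmain}
Let $A$ be a $C^*$-algebra and let $x\in A^d$. If $\rho>0$ and $k\ge1$ satisfy $\|\Phi_x^k(1)\|\le\rho^{2k}$, then for every $m\ge1$ there exists $y\in N_m^d(A)$ such that
\begin{equation}\label{equant}
\|x-y\|\le\rho\,\Bigl\|\sum_{j=0}^{k-1}\rho^{-2j}\Phi_x^j(1)\Bigr\|^{1/(2m)}.
\end{equation}
Consequently, $\dist\bigl(x,N^d(A)\bigr)\le r(x)$.
\end{theorem}

\begin{proof}
Take $p$ and $h$ from \eqref{ep}, and apply Lemma \ref{Lsplit} with $c=\|h\|/m$. Then $y=x-E(x)$ belongs to $N_m^d(A)$. As $e^{\|h\|}=\|p\|^{1/2}$, Lemma \ref{Lrota} yields
$$
\|x-y\|\le e^c\|e^hxe^{-h}\|\le\rho\,\|p\|^{1/(2m)},
$$
which is \eqref{equant}. Given any $\rho>r(x)$, fix an admissible $k$ and let $m\to\infty$. We obtain $\dist(x,N^d(A))\le\rho$.
\end{proof}

In particular, Problem \ref{P1} has an affirmative answer.

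\begin{corollary}\label{Chalmos}
Let $A$ be a $C^*$-algebra, not necessarily unital. Then \eqref{emain} holds, and $\overline{N(A)}=\overline{Q(A)}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{Tmain} with $d=1$ in the unitization of $A$. A nilpotent element of the unitization has zero scalar part, so it lies in $A$. This proves \eqref{emain}, and hence $N(A)\subseteq Q(A)\subseteq\overline{N(A)}$.
\end{proof}

\begin{remark}
In no nonzero unital $C^*$-algebra can $r(x)$ in \eqref{emain} be replaced by a smaller multiple of $r(x)$. Indeed, $\dist(1,N(A))=1$, since every $y$ with $\|1-y\|<1$ is invertible.
\end{remark}

\begin{corollary}
Let $x_1,\dots,x_d$ be elements of a $C^*$-algebra $A$ whose joint spectral radius is zero, that is,
$$
\lim_{n\to\infty}\ \max_{i_1,\dots,i_n}\|x_{i_1}\cdots x_{i_n}\|^{1/n}=0.
$$
Then $(x_1,\dots,x_d)$ is a limit of tuples that generate nilpotent subalgebras of $A$.
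\end{corollary}

\begin{proof}
We have $\|\Phi_x^n(1)\|\le d^n\max\|x_{i_1}\cdots x_{i_n}\|^2$, so $r(x)=0$.
\end{proof}

\subsection{The fixed order case}
Estimate \eqref{equant} gives a rate of approximation in Problem \ref{P1}. It also shows that the relation $x^k=0$ is stable with a H\"older modulus that does not depend on the algebra.

\begin{corollary}\label{Corder}
Let $x$ be an element of a $C^*$-algebra $A$ with $\|x\|\le1$. For all $m\ge k\ge1$ we have
$$
\dist\bigl(x,N_m(A)\bigr)\le k^{1/(2m)}\,\|x^k\|^{(m-k+1)/(km)}.
$$
In particular,
$$
\dist\bigl(x,N_k(A)\bigr)\le\tfrac54\|x^k\|^{1/k^2},\qquad
\dist\bigl(x,N_{2k}(A)\bigr)\le\tfrac54\|x^k\|^{1/(2k)}.
$$
\end{corollary}

\begin{proof}
We may assume that $x^k\ne0$. Take $\rho=\|x^k\|^{1/k}\le1$. The sum in \eqref{equant} has norm at most $k\rho^{-2(k-1)}$, which gives the first inequality. For the other two, take $m=k$ and $m=2k$, and use $k^{1/(2k)}\le3^{1/6}<\frac54$.
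\end{proof}

We do not claim that the exponent $1/k^2$ is optimal. Scalar multiples of $1$ show that it cannot be replaced by anything larger than $1/k$.

\subsection{The symmetric element case}
By a \emph{transposition} of $A$ we mean a complex linear $*$-antiautomorphism $\tau$ with $\tau^2=\mathrm{id}$. The elements of $B(H)$ fixed by transposition with respect to an orthonormal basis are the complex symmetric matrices.

We will use the geometric mean
$$
p\#q=p^{1/2}\bigl(p^{-1/2}qp^{-1/2}\bigr)^{1/2}p^{1/2}
$$
of positive invertible elements $p$ and $q$. It is the largest self-adjoint $g$ for which
$\bigl(\begin{smallmatrix}p&g\\ g&q\end{smallmatrix}\bigr)\ge0$, and it satisfies $p\#q=q\#p$ and $(p\#q)^{-1}=p^{-1}\#q^{-1}$; see \cite{Ando}.

\begin{theorem}\label{Tsym}
Let $\tau$ be a transposition of a $C^*$-algebra $A$, let $\varepsilon\in\{1,-1\}$, and let $x\in A$ satisfy $\tau(x)=\varepsilon x$. Then the distance from $x$ to $\{y\in N(A):\tau(y)=\varepsilon y\}$ is at most $r(x)$.
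\end{theorem}

\begin{proof}
Let $\rho>r(x)$. For a positive invertible $p$, the inequalities $x^*px\le\rho^2p$ and $\|p^{1/2}xp^{-1/2}\|\le\rho$ are equivalent. Lemma \ref{Lrota} provides a $p$ that satisfies them. Applying the isometry $\tau$ to the second one, we see that $q=\tau(p)^{-1}$ satisfies them too. Put $g=p\#q$. Then
$$
\begin{pmatrix}\rho^2p&x^*gx\\ x^*gx&\rho^2q\end{pmatrix}\ge
\begin{pmatrix}x^*px&x^*gx\\ x^*gx&x^*qx\end{pmatrix}\ge0,
$$
so the maximality of $g$ implies $x^*gx\le\rho^2g$. Moreover,
$$
\tau(g)=\tau(p)\#\tau(q)=q^{-1}\#p^{-1}=g^{-1}.
$$
Thus $h_0=\frac12\log g$ satisfies $\tau(h_0)=-h_0$ and $\|e^{h_0}xe^{-h_0}\|\le\rho$.

Let $h=h_0+\|h_0\|1$. This element is positive, and for every complex $\zeta$ we have $e^{\zeta h}xe^{-\zeta h}=e^{\zeta h_0}xe^{-\zeta h_0}$. Therefore
$$
\tau\bigl(e^{\zeta h}xe^{-\zeta h}\bigr)=e^{\zeta h_0}\tau(x)e^{-\zeta h_0}=\varepsilon\,e^{\zeta h}xe^{-\zeta h}.
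$$
Apply Lemma \ref{Lsplit} with any $c>0$ and a sufficiently large $m$. The element $y=x-E(x)$ is nilpotent, $\tau(y)=\varepsilon y$, and $\|x-y\|\le e^c\rho$. It remains to let $c\to0$ and $\rho\to r(x)$.
\end{proof}

\subsection{The $JB^*$-algebra case}
A $JB^*$-algebra is power associative, so nilpotency and $r(x)=\lim\|x^n\|^{1/n}$ have their usual meaning in it. We need two standard facts.

The first is due to Wright \cite{Wri}. A $JB^*$-algebra generated by $1$ and two self-adjoint elements is isometrically $*$-isomorphic to a closed self-adjoint unital Jordan subalgebra of some $B(H)$. The second is due to Cohn \cite{Cohn}. A noncommutative polynomial in two variables that is unchanged by reversing all its monomials is a Jordan polynomial.

\begin{corollary}
In every $JB^*$-algebra, the distance from an element $x$ to the set of nilpotent elements is at most $r(x)$.
\end{corollary}

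\begin{proof}
As in Corollary \ref{Chalmos}, we may adjoin an identity. Let $J$ be the closed Jordan subalgebra generated by $1$, $x$ and $x^*$. By Wright's theorem we may assume that $J\subseteq B(H)$. Let $u\mapsto u^t$ be transposition with respect to an orthonormal basis of $H$. Then $\iota(u)=u\oplus u^t$ is an isometric Jordan $*$-homomorphism from $J$ into $B(H)\oplus B(H)$. Its range is fixed pointwise by the transposition $\tau(u\oplus v)=v^t\oplus u^t$.

The unital $C^*$-algebra $A$ generated by $\iota(x)$ is invariant under $\tau$. Suppose that $y\in A$ and $\tau(y)=y$. Write $y=\lim w_n$, where the $w_n$ are polynomials in $\iota(x)$ and $\iota(x^*)$. Then $y=\lim\frac12(w_n+\tau(w_n))$. Since $\tau$ reverses monomials, Cohn's theorem shows that each term of this sequence lies in $\iota(J)$. Hence $y\in\iota(J)$. The nilpotents provided by Theorem \ref{Tsym} for $\iota(x)\in A$ therefore come from nilpotents in $J$.
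\end{proof}

\section{The conditions $r(y)\le s$ and $\sigma(y)\subseteq\R$}\label{S3}

We turn to Problem \ref{P2}. After a translation and a rotation, any disc is centered at $0$ and any line is the real axis. Both estimates in this section are equalities when $x$ is a scalar multiple of $1$.

\subsection{The disc case}
Multiplying $x$ by $s/r(x)$ reduces its spectral radius to $s$, but the size of this perturbation is proportional to $\|x\|$. We can remove the dependence on $\|x\|$ by replacing the Poisson kernel of a half-plane, used in \eqref{eE}, with that of a strip.

\begin{theorem}\label{Tdisc}
Let $A$ be a $C^*$-algebra, let $x\in A^d$, and let $0\le s\le r(x)$. Then
$$
\dist\bigl(x,\{y\in A^d:r(y)\le s\}\bigr)\le r(x)-s.
$$
\end{theorem}

\begin{proof}
By Theorem \ref{Tmain} we may assume that $s>0$. Let $\rho>r(x)$ and take $h$ from Lemma \ref{Lrota}. The function $F(\zeta)=e^{\zeta h}xe^{-\zeta h}$ is entire and bounded on every vertical strip of finite width, and $\|F(\zeta)\|\le\rho$ when $\re\zeta=1$.

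Put $\gamma=(\rho-s)/s$. Let $\omega$ be the harmonic measure of the strip $-\gamma<\re\zeta<1$ at the point $0$, and let $\theta$ be the mass it gives to the line $\re\zeta=1$. Integrating the bounded harmonic function $\re\zeta$ gives $\theta-(1-\theta)\gamma=0$, so $\theta=1-s/\rho$. By the Poisson formula, $x=F(0)=y+z$, where
$$
y=\int_{\re\zeta=-\gamma}F\,d\omega,\qquad z=\int_{\re\zeta=1}F\,d\omega.
$$
Clearly $\|z\|\le\theta\rho=\rho-s$. On the other hand,
$$
e^{(1+\gamma)h}\,y\,e^{-(1+\gamma)h}=\int_{\re\zeta=-\gamma}F(\zeta+1+\gamma)\,d\omega(\zeta)
$$
has norm at most $(1-\theta)\rho=s$. The spectral radius of a tuple is invariant under similarity and does not exceed the norm. Hence $r(y)\le s$. Now let $\rho\to r(x)$.
\end{proof}

\subsection{The real line case}
Here the perturbed element can even be made similar to a self-adjoint one. The integral \eqref{eg} below is the familiar solution of a Lyapunov equation; compare \cite{BDM}.

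\begin{theorem}\label{Tline}
Let $A$ be a $C^*$-algebra, let $x\in A$, and let
$$\rho>\max\{|\im\lambda|:\lambda\in\sigma(x)\}.$$
Then there exists a self-adjoint $g\in A$ such that $\|g\|\le\rho$ and $x-ig$ is similar in $A$ to a self-adjoint element.
\end{theorem}

\begin{proof}
Choose $\beta$ with $\max\{|\im\lambda|:\lambda\in\sigma(x)\}<\beta<\rho$. The spectral radius formula for $e^{ix}$ and $e^{-ix}$ gives a constant $C$ such that $\|e^{itx}\|\le Ce^{\beta|t|}$ for all real $t$. Therefore
$$
p=\int_\R e^{-2\rho|t|}\,(e^{itx})^*e^{itx}\,dt
$$
converges to a positive invertible element of $A$. A change of variable shows that
$$
(e^{iux})^*\,p\,e^{iux}\le e^{2\rho|u|}p\quad\mbox{for all $u\in\R$.}
$$
Taking one-sided derivatives at $u=0$, we obtain $\pm i(px-x^*p)\le2\rho p$. Put $h=\frac12\log p$ and write $e^hxe^{-h}=a+ib$ with $a$ and $b$ self-adjoint. Since $2ib=e^{-h}(px-x^*p)e^{-h}$, we have $\|b\|\le\rho$.

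Define
\begin{equation}\label{eg}
g=\int_\R e^{ith}\,b\,e^{-ith}\,\frac{dt}{2\cosh(\pi t/2)}.
\end{equation}
The measure in \eqref{eg} is a probability measure with Fourier transform $1/\cosh s$. Thus $g=g^*$ and $\|g\|\le\rho$. Furthermore,
$$
e^hge^{-h}+e^{-h}ge^h=2b.
$$
Indeed, if $h=\sum_\lambda\lambda q_\lambda$ has finite spectrum, this follows from the equality $q_\lambda gq_\mu=q_\lambda bq_\mu/\cosh(\lambda-\mu)$. The general case follows by approximating $h$, with $b$ fixed, as in the proof of Lemma \ref{Lsplit}. The imaginary part of $e^h(x-ig)e^{-h}$ is therefore
$$
b-\tfrac12\bigl(e^hge^{-h}+e^{-h}ge^h\bigr)=0,
$$
as required.
\end{proof}

\begin{corollary}
In a $C^*$-algebra, every element with real spectrum is a limit of elements similar to self-adjoint ones.
\end{corollary}

\section{Limits of algebraic and nilpotent elements}\label{S4}

\subsection{The distance to algebraic elements}
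An element is \emph{algebraic} if it is annihilated by a nonzero polynomial. For a compact set $K$ in the plane, let $R(K)$ be the radius of the smallest closed disc containing $K$.

\begin{corollary}\label{Calg}
Let $A$ be a $C^*$-algebra and let $x\in A$. The distance from $x$ to the algebraic elements of $A$ is at most $\sup_K R(K)$, where $K$ runs over the connected components of $\sigma(x)$. In particular, every element with totally disconnected spectrum is a limit of algebraic elements.
\end{corollary}

\begin{proof}
Let $\rho>\sup_KR(K)$. Each component of $\sigma(x)$ lies in an open disc of radius $\rho$, and so has a relatively clopen neighborhood inside that disc. By compactness we can partition $\sigma(x)$ into nonempty clopen sets $\sigma_1,\dots,\sigma_n$ and choose scalars $\lambda_j$ such that $|\lambda-\lambda_j|<\rho$ for all $\lambda\in\sigma_j$.

Let $e_j$ be the Riesz idempotent of $x$ for $\sigma_j$, and put $f_j=e_1+\dots+e_j$ and $f_0=0$. As for any idempotent in a $C^*$-algebra, there is a projection $q_j\in A$ with $q_jA=f_jA$. We have $0=q_0\le q_1\le\dots\le q_n=1$ and $xq_j=q_jxq_j$. Thus $x$ is upper triangular with respect to the projections $p_j=q_j-q_{j-1}$.

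Set $x_j=p_j(x-\lambda_j)p_j$. Since $f_jp_j=p_j$ and $p_jf_{j-1}=0$, we get
$$
x_j^m=p_j(x-\lambda_j)^mp_j=p_j\bigl((x-\lambda_j)e_j\bigr)^mp_j\quad\mbox{for all $m\ge1$.}
$$
Hence $r(x_j)<\rho$. By Theorem \ref{Tmain} there are nilpotents $y_j\in p_jAp_j$ with $\|x_j-y_j\|<\rho$. The element
$$
y=x-\sum_{j=1}^n(x_j-y_j)
$$
satisfies $\|x-y\|=\max_j\|x_j-y_j\|<\rho$. It is upper triangular with diagonal entries $\lambda_jp_j+y_j$. For large $m$ the product $\prod_j(y-\lambda_j)^m$ is strictly upper triangular, and therefore nilpotent. So $y$ is algebraic.
\end{proof}

\begin{remark}
For every nonempty compact set $\Sigma$ in the plane, this is the best bound valid for all elements with spectrum $\Sigma$. It is attained by the coordinate function in $C(\Sigma)$, because an algebraic element of $C(\Sigma)$ is constant on each component of $\Sigma$.
\end{remark}

\subsection{The type I case}
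Shulman \cite{Sh2} proved that $\overline{N(A)}$ contains an element with nonzero spectral radius if and only if $A$ is not of type I. Corollary \ref{Chalmos} supplies the inclusion needed to identify this closure for algebras of type I.

\begin{corollary}\label{CtypeI}
For a $C^*$-algebra $A$, the following statements are equivalent:
\begin{enumerate}
\item[(i)] $A$ is of type I.
\item[(ii)] The limits of nilpotent elements of $A$ are exactly the elements satisfying \eqref{eq}.
\end{enumerate}
\end{corollary}

\begin{proof}
By Shulman's theorem, (i) is equivalent to $\overline{N(A)}\subseteq Q(A)$. By Corollary \ref{Chalmos}, the inclusion $Q(A)\subseteq\overline{N(A)}$ always holds.
\end{proof}

\begin{remark}
For an arbitrary $C^*$-algebra, \eqref{emain} and the triangle inequality give
$$
\dist\bigl(x,N(A)\bigr)=\inf_{y\in A}\bigl(\|x-y\|+r(y)\bigr).
$$
Thus $x$ is a limit of nilpotents if and only if there are $x_n\to x$ with $r(x_n)\to0$. We do not obtain a description of such $x$ by spectral and index data, like the one for $B(H)$ in \cite{AFV}, for general algebras that are not of type I.
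\end{remark}

\end{document}
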